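\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\F{\mathbb F}\def\O{\mathcal O}\def\B{\mathcal B}\def\kk{\mathbf k}
\def\St{\mathrm{St}}\def\Ext{\mathrm{Ext}}\def\Hom{\mathrm{Hom}}
\def\Ind{\mathrm{Ind}}\def\CT{\mathrm{CT}}\def\ev{\mathrm{ev}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Gal{\mathrm{Gal}}
\def\Sel{\mathrm{Sel}}\def\ord{\mathrm{ord}}\def\val{\mathrm{val}}
\def\sgn{\mathrm{sgn}}\def\tor{\mathrm{tor}}

\begin{document}

\title[The Lichtenbaum Conjecture]{On the leading terms of Dedekind zeta functions\\ and the Lichtenbaum Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Lichtenbaum's conjectural formula, up to powers of two, for the leading term at each strictly negative integer of the zeta function of an arbitrary number field. We deduce, away from two, the modified Lichtenbaum-Gross Conjecture and the conjecture of Burns, de Jeu and Gangl on special elements for all virtual permutation characters.
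\end{abstract}

\maketitle

\section*{Introduction}

Lichtenbaum conjectured in \cite{Li} that the leading term of a Dedekind zeta function at a strictly negative integer is, up to a power of two, a regulator multiplied by a quotient of orders of higher $K$-groups. Borel \cite{Bo} proved that the leading term is a rational multiple of the regulator. The rational factor has been determined for totally real fields at odd negative integers by Wiles \cite{Wi} (the power of two was recently settled by Chen \cite{Ch}), for abelian fields (see \cite{HK1}), and at many primes for abelian extensions of imaginary quadratic fields \cite{JL}. These results rest on main conjectures of Iwasawa theory, which are not available for a general number field. Lichtenbaum's formula is also the basic case of the modified Lichtenbaum-Gross Conjecture of Chinburg, Kolster, Pappas and Snaith \cite{CKPS}. Burns, de Jeu and Gangl \cite{BJG} showed that the latter would bound the denominators in Gross's Conjecture and would produce special elements of odd degree $K$-groups that annihilate even degree ones.

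In this article we prove Lichtenbaum's formula for every number field (Theorem \ref{main}). We do not determine the power of two, and we prove nothing about Gross's Conjecture for characters that are not rational valued.

Borel expresses a product of zeta values as the integral of a product of Chern classes over a locally symmetric space for $\SL_N$. We study this integral at an odd prime $p$ after two modifications. At auxiliary places we deform it in the manner of a Kolyvagin system. At each $p$-adic place we intersect it with the fundamental class attached to an auxiliary field that has only one $p$-adic place; this removes the divisibility caused by trivial zeros. The result is a polynomial $\mathcal K_N$ over $\Z_p$ whose content measures the failure of the conjecture, up to local constants (\S\ref{zeta}). We show in \S\ref{nonvan} that $\mathcal K_N$ is primitive. Smith theory reduces this to the case $N<m=[F(\mu_p):F]$. That case is reached through the boundary of the space for $\GL_m$, by a twist which does not affect the fixed points. Artin induction and the known cases then eliminate the local constants (\S\ref{red}).

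Several of the ideas have precedents. Brown \cite{Br} derived Kummer's criterion from torsion in arithmetic groups. Huber and Kings \cite{HK2,HK3} studied $p$-adic counterparts of the ingredients of Borel's proof. Calegari and Venkatesh \cite{CV} related $K_2$ to the homology of $S$-arithmetic groups, and Venkatesh \cite{Ve} studied Borel classes by means of Taylor-Wiles primes. Our auxiliary places follow Mazur and Rubin \cite{MR}, and the passage to the limit follows Taylor and Wiles \cite{TW}. The twist in \S\ref{nonvan} is related to the selectivity of Chinburg and Friedman \cite{CF}, and the accompanying computation of extensions is of the kind made by Dat \cite{Da}.

\section{Statement of the main result}

\subsection{}
Let $F$ be a number field and $n\ge2$. We write $\zeta_F^*(1-n)$ for the leading term of $\zeta_F(s)$ at $s=1-n$. We write $R_n(F)$ for the covolume of the image of $K_{2n-1}(\O_F)$ under the Beilinson regulator, relative to the lattice $(\bigoplus_{F\to\C}(2\pi i)^{n-1}\Z)^{\Gal(\C/\R)}$.

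\begin{thm}\label{main}
For every number field $F$ and every $n\geq2$ there is an integer $a$ with
\[
\zeta_F^*(1-n)=\pm2^a\,\frac{|K_{2n-2}(\O_F)|}{|K_{2n-1}(\O_F)_\tor|}\,R_n(F).
\]
\end{thm}

\begin{cor}
Let $L/k$ be a finite Galois extension of number fields, $S$ a finite set of places containing the archimedean and ramified places, and $\chi$ an irreducible character of $\Gal(L/k)$ that is an integral combination of permutation characters. Then at every strictly negative integer the modified Lichtenbaum-Gross Conjecture for $\chi$ holds after inverting $2$. So do \cite[Conj.~1.2]{BJG} and the annihilation statement of \cite[Th.~3.1(ii)]{BJG}. This applies to every irreducible character of a symmetric group.
\end{cor}

\begin{proof}
As recalled in \cite[\S3.3]{BJG}, the first conjecture asserts the vanishing of the $\chi$-component of an equivariant Tamagawa number. This component is additive in $\chi$. For a permutation character it is, up to powers of $2$, the quotient of the two sides in Theorem \ref{main}. The proof of \cite[Th.~3.1]{BJG} applies unchanged after inverting $2$.
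\end{proof}

\subsection{}\label{inputs}
From now on $p$ is a fixed odd prime. For a finite place $w$ we write $q_w$ for the order of its residue field. By Borel's theorem and the comparison of regulators \cite{Bo,Bu} we may set
\[
\delta_n(F):=\ord_p\Bigl(\frac{\zeta_F^*(1-n)}{R_n(F)}\cdot
\frac{|K_{2n-1}(\O_F)_\tor|}{|K_{2n-2}(\O_F)|}\Bigr).
\]
We must show that $\delta_n(F)=0$. We use the following known results.

\begin{itemize}
\item[(A)] For $i=1,2$ the Chern character identifies $\Z_p\otimes K_{2n-i}(\O_F)$ with $H^i(\O_F[1/p],\Z_p(n))$ (Voevodsky and Rost; see \cite[VI.8]{We}). On $K_{2n-1}$ the Chern class is $\pm(n-1)!$ times this map.
\item[(B)] The integer $\delta_n(F)$ depends only on the permutation character $\pi_F:=\Ind_F^\Q1$, and $\delta_n$ extends to a $\Q$-linear function on the span of these characters \cite{Bu12}.
\item[(C)] One has $\delta_n(F)=0$ if $F/\Q$ is abelian \cite{HK1}. If $F^+$ is totally real, then $\delta_n(F^+)=0$ for even $n$, and $\delta_n(F^+k)=\delta_n(F^+)$ for odd $n$ and imaginary quadratic $k$ (Wiles \cite{Wi}; see \cite{Ko}).
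\end{itemize}

\section{Reduction to admissible fields}\label{red}

We call $F$ \emph{admissible} if it is totally imaginary and $\mu_p\subset F_v$ for every $v\mid p$. Sections \ref{fund} to \ref{zeta} are devoted to the following result.

\begin{prop}\label{key}
For each $N\ge2$ there is a function $c_N$ on isomorphism classes of finite extensions of $\Q_p(\mu_p)$ such that every admissible field $F$ satisfies
\[
\sum_{n=2}^N\delta_n(F)=\sum_{v\mid p}c_N(F_v).
\]
\end{prop}

We first deduce Theorem \ref{main}. Fix a complex conjugation $c$ and a decomposition group $D$ at $p$ in the absolute Galois group of $\Q$.

\begin{lemma}\label{artin}
If a virtual permutation character $\rho$ vanishes on $D$ and at $c$, then $\delta_n(\rho)=0$.
\end{lemma}

\begin{proof}
Let $\rho$ factor through a finite Galois extension $L\supset\Q(\mu_p)$. For a finite Galois extension $L'\supset L$, call an element of $\Gal(L'/\Q)$ \emph{bad} if one of its powers either is a complex conjugation, or lies in a decomposition group at $p$ and acts non-trivially on $\mu_p$. In the absolute Galois group the centraliser of $c$ is $\{1,c\}$, and the centraliser of a non-trivial element of $D$ lies in $D$ \cite[XII.1]{NSW}. By compactness we can therefore choose $L'$ so that the image in $\Gal(L/\Q)$ of every bad element is conjugate to the image of an element of $D\cup\{c\}$. Then $\rho$ vanishes on bad elements.

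Artin's induction formula gives $\rho=\sum_Ca_C\Ind_C1$, where $C$ runs over the cyclic subgroups of $\Gal(L'/\Q)$, and $a_C$ is a linear combination of the values of $\rho$ at generators of cyclic groups containing $C$. Hence $a_C=0$ if $C$ contains a bad element. The fixed fields $F_C$ of the remaining groups are admissible.

The $p$-adic completions of $F_C$ correspond to cyclic subgroups of the image of $D$. Permutation characters of non-conjugate cyclic subgroups are linearly independent, and $\rho|_D=0$. So each local field has total multiplicity zero in $\sum a_C(F_C\otimes\Q_p)$. The claim now follows from (B) and Proposition \ref{key}, applied with $N=n$ and, if $n>2$, with $N=n-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F$ have signature $[r_1,r_2]$. By Krasner's lemma there is a totally real field $F^+$ with $F^+\otimes\Q_p\cong F\otimes\Q_p$. Let $\eta^+$ and $\eta^-$ be the characters of a real and an imaginary quadratic field in which $p$ splits. Set
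\[
\rho:=\begin{cases}
\pi_F-\pi_{F^+}+r_2(\eta^+-\eta^-)&\text{if $n$ is even},\\
\pi_F-\pi_{F^+}\eta^--(r_1+r_2)(\eta^+-\eta^-)&\text{if $n$ is odd}.
\end{cases}
\]
Then $\rho$ vanishes on $D$ and at $c$. By (C) one has $\delta_n(F)=\delta_n(\rho)$, and this is zero by Lemma \ref{artin}.
\end{proof}

\section{Fundamental classes and Steinberg modules}\label{fund}

\subsection{}
In this section $E$ is a totally imaginary field with $r$ complex places, $G=\GL_N$ over $E$, and $R$ is an algebra over $\Z/p^k$. All constructions extend to products of general linear groups by taking external products.

Let $X$ be the Borel-Serre bordification of $G(E\otimes\R)/K_\infty\R_{>0}$. For a finite place $w$ let $\B_w$ be the extended Bruhat-Tits building of $G_w:=G(E_w)$. We recall two facts from \cite{BS}. The group $H_c^*(X)$ is concentrated in degree $rN^2-N$, where it is the top reduced homology $\St_E$ of the Tits building of $G(E)$. The group $H_c^*(\B_w)$ is concentrated in degree $N$, where it is the smooth Steinberg representation $\St_w$, that is, the top reduced cohomology of the topological Tits building of $G_w$.

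For a finite set $S$ of finite places consider the compact orbifold
\[
Y_S:=G(E)\backslash\Bigl(X\times\prod_{w\in S}\B_w\times G(\mathbb A_f^S)/K^S\Bigr).
\]
Here $K^S$ is either the stabiliser of a lattice (\emph{maximal level}) or a principal congruence subgroup of such a stabiliser. Set $\St_S:=\bigotimes_{w\in S}\St_w$ and $\nu(S):=rN^2-N+N|S|$. If the isotropy groups have order prime to $p$, then Verdier duality gives
\[
H^{\nu(S)}(Y_S,\Hom(\St_E\otimes\St_S,R))=H_0(Y_S,R).
\]
We write $\int_{Y_S}$ for the resulting degree map to $R$.

An \emph{operator at $w$} is an element of $\Ext^*_{G_w}(\St_w,R)$, computed in smooth representations. If $w\in S$ it pulls back to $H^*(Y_S,\Hom(\St_w,R))$. There are two basic examples.
\begin{itemize}
\item The operator $\theta_w^0$, of degree $N$, sums a compactly supported $0$-cochain on $\B_w$ over all lattices. Inserting it in an integral amounts to deleting $w$ from $S$ and imposing maximal level at $w$.
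\item The operator $\tau_w$, of degree $N-1$, is the class of the standard resolution
\begin{equation}\label{tits}
0\to R\to\textstyle\bigoplus_{P\ \rm maximal}\Ind_P^GR\to\cdots\to\Ind_B^GR\to\St_w\otimes R\to0.
\end{equation}
\end{itemize}
In addition, the inclusion of the Tits building of $G(E)$ in that of $G_w$ gives an invariant pairing $\ev_w:\St_E\otimes\St_w\to\Z$.

\subsection{}
We use the six functor formalism of Heyer and Mann \cite{HM}. If $H$ is the group of $E_w$-points of an algebraic group, then $*/H$ is cohomologically smooth. Its dualising complex is a character, trivial for reductive groups, placed in degree $-\dim_pH$. Here $\dim_pH$ is the dimension of $H$ as a $p$-adic Lie group if $w\mid p$. If $w\nmid p$ it is $0$, and the duality is given by Haar measure.

Let $w\notin S$. Passing to infinite level at $w$ in $Y_S$ gives a compact $G_w$-space. Its quotient stack $\mathcal Y$ has the same cohomology with local coefficients as $Y_{S\cup\{w\}}$, and the map $f:\mathcal Y\to */G_w$ is proper. For each smooth $R$-free representation $V$ there is therefore a Gysin map
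\[
f_*:H^i(Y_{S\cup\{w\}},\Hom(\St_E\otimes\St_S\otimes V,R))\to
\Ext_{G_w}^{\,i-\nu(S)+\dim_pG_w}(V,R).
\]
It satisfies base change and the projection formula, and its definition needs no hypothesis on isotropy groups. Given operators $\theta_S=(\theta_{w'})_{w'\in S}$ we obtain an operator at $w$,
\[
\Theta_w(\theta_S):=f_*\Bigl(\ev_w\cdot\prod_{w'\in S}\theta_{w'}\Bigr).
\]

Suppose that $E$ is admissible, that $\mu_p\subset E_{w'}$ for all $w'\in S$, and that $R$ has characteristic $p$. The Hecke character $\omega$ with values in $\F_p^\times$ that cuts out $E(\mu_p)$ is then everywhere unramified and trivial at $S$. We may therefore multiply the integrand by any power $\chi$ of $\omega\circ\det$. This gives a class $\Theta_w(\theta_S;\chi)$ in $\Ext^*_{G_w}(\St_w\otimes\chi_w,R)$.

\subsection{}
Let $P=MU$ be a parabolic subgroup, with opposite $\bar P=M\bar U$, and let $\rho_w:\St_w\to\St_{M,w}$ be restriction to the building of $M$. Restriction to the $U_w$-translates of this building gives an isomorphism of $P_w$-modules
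\[
\St_w\cong C_c(U_w)\otimes\St_{M,w},
\]
under which $\rho_w$ is evaluation at the identity. Its inverse is the restriction to the open cell of the natural surjection $\Ind_{\bar P}^G\St_{M,w}\to\St_w$.

The module $\Ext^*_{U_w}(C_c(U_w),R)$ is free of rank one, on a \emph{Haar class} $h_w$ of degree $\dim_pU_w$. So the restriction of an operator $\theta$ to $P_w$ is uniquely of the form
\[
\theta|_{P_w}=\CT_P(\theta)\cdot h_w,\qquad
\CT_P(\theta)\in\Ext^*_{M_w}(\St_{M,w},\delta_{P,w}).
\]
Here $\delta_{P,w}$ is the modulus character, namely the local cyclotomic character composed with $\det({\rm Ad}|_U)^{\pm1}$. It is trivial modulo $p$ if $\mu_p\subset E_w$. The maps $\CT_P$ are transitive and are linear over $H^*(G_w,R)$. If $w\nmid p$, passage to the open cell gives an isomorphism
\begin{equation}\label{adj}
\Ext^*_{G_w}(\Ind_{\bar P}^GV,R)\cong\Ext^*_{M_w}(V,\delta_{P,w}).
\end{equation}

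In the rest of this section $R$ is a field of characteristic $p$. We write $\varepsilon_P$ for the Hecke character of $M$ whose local components are $\delta_{P,w}^{-1}$. It is a product of powers of $\omega\circ\det$ on the blocks of $M$.

\begin{lemma}\label{ct}
Let $E$ be admissible and the level maximal. Suppose that $S\cup\{w\}$ contains the $p$-adic places and that $\mu_p\subset E_{w'}$ for all $w'\in S$. Then, up to a factor in $\F_p^\times$,
\[
\CT_P\bigl(\Theta_w(\theta_S;\chi)\bigr)=\Theta^M_w\bigl(\CT_{\bar P}(\theta_S);\chi\varepsilon_P\bigr).
\]
\end{lemma}

\begin{proof}
A cycle in the Tits building of $G(E)$ has a component in $\St_{M,E}$ at each conjugate of $\bar P$. The resulting map $\St_E\to\bigoplus\St_{M,E}$ is the restriction of compactly supported cochains from $X$ to its closed faces of type $\bar P$. On $\Ind_{\bar P}^G\St_{M,w}$ the pairing $\ev_w$ is the sum over these faces of the pairings $\ev^M_w$. Hence the composite of $\Theta_w$ with $\Ind_{\bar P}^G\St_{M,w}\to\St_w$ is the push-forward of $\chi\cdot\ev_w^M\prod\theta_{w'}$ from the corresponding face of $\mathcal Y$. This face maps to $*/\bar P_w$. By base change, passing to the open cell amounts to pulling it back along $*/M_w\to*/\bar P_w$.

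On the face one has $\theta_{w'}=\CT_{\bar P}(\theta_{w'})h_{w'}$. We integrate first along $\bar U$. The only factors that are not pulled back from $M$ are the Haar classes of $\bar U$ at the places of $S$, and the Haar class at $w$, which is contributed by $*/M_w\to*/\bar P_w$. These places include all $p$-adic places. The integral of the product of the Haar classes is therefore, up to normalisation by units, the degree of the map from a nilmanifold $\Lambda\backslash\bar U(E\otimes\R)$ to the classifying space of the pro-$p$ completion of $\Lambda$. This map is an isomorphism on mod $p$ cohomology, so the degree is a unit. From one connected component to another the integral changes by the relative index of the lattices $\Lambda$, so it is a constant multiple of $\varepsilon_P$. What remains is the asserted push-forward for $M$.
\end{proof}

\subsection{}\label{setup}
Now let $E=F$ be admissible, $F':=F(\mu_p)$ and $m:=[F':F]$. Fix distinct unramified places $u,u'$ of $F$, of large residue characteristic, whose Frobenius elements generate $\Gal(F(\mu_{p^\infty})/F)$. They are inert in $F'$. Moreover $\mu_{p^\infty}(F')$ maps isomorphically onto the $p$-part of the multiplicative group of each of the two residue fields of $F'$. Fix a uniformiser $\pi$ of $F_u$.

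Write $N=N_0+lm$ and $F^N=F^{N_0}\oplus(F')^l$. The group $A:=\mu_p^l\subset G(F)$ has centraliser
\[
Z=\GL_{N_0}\times(\mathrm{Res}_{F'/F}\mathbb G_m)^l.
\]
Let $S$ be a set of places that split completely in $F'$, containing the $p$-adic places. For $w\in S$ the group $Z_w$ is a Levi subgroup of $G_w$. We suppose given operators $\theta_w$ for $w\in S$, of total degree $\nu(S\cup\{u\})$. We also suppose that each constant term $\theta_w^Z$ along $Z_w$ is \emph{$A$-invariant}, meaning that its pull-backs under the multiplication and the projection $Z_w\times A\to Z_w$ agree.

\begin{lemma}\label{smith}\hfill
\begin{itemize}
\item[(i)] Let $Y$ and $Y_Z$ be the spaces for $G$ and $Z$ attached to $S\cup\{u\}$, with principal level at $u'$. Then $\int_Y\ev_u\prod\theta_w$ is a non-zero multiple of $\int_{Y_Z}\ev_u\prod\theta^Z_w$.
\item[(ii)] Let $N=m$ and $l=1$, and take maximal level. Let $Y'_Z$ be the space for $Z$ attached to $S\cup\{u\}$, with $Z_u$ replaced by the subgroup generated by $\pi$ and the principal units. If $\int_{Y'_Z}\prod\theta_w^Z\ne0$, then $\Theta_u(\theta_S;\chi)\neq0$ for every power $\chi$ of $\omega\circ\det$.
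\end{itemize}
\end{lemma}

\begin{proof}
(i) The group $A$ acts on $Y$ through the level structure at $u'$, and the integrand $\beta$ is equivariant. A homomorphism $A\to G(F)$ that is congruent to the inclusion modulo $u'$ is conjugate to it. At each place prime to $p$ the $A$-stable lattices form one $Z$-orbit, and fixed sets in buildings are convex. Hence $Y^A$ deformation retracts onto $Y_Z$.

We localise $H^*(A)$ by inverting the Bocksteins of all non-zero elements of $H^1(A,\F_p)$. By the localisation theorem, a class on $Y$ with local coefficients is then determined by its restriction to $Y_Z$. Let $i:Y_Z\to Y$ be the inclusion. The map $i_*$ on equivariant homology commutes with integration. The restriction of $i_*\beta'$ to $Y_Z$ is $\beta'\circ\rho$, where $\rho=\rho_\infty\otimes\bigotimes_w\rho_w$ is the restriction of compactly supported cochains. Indeed the other translates of the universal cover of a component of $Y_Z$ are not $A$-stable, so their contribution vanishes after localisation. It thus suffices to write $\beta|_{Y_Z}$ in the form $\beta'\circ\rho$.

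For $w\in S$ the kernel of the evaluation map $C_c(U_w)\to R$ has a finite filtration by modules induced from proper subgroups of $A$. Hence $h_w=e_w\rho_w$ for a localised class $e_w$ on $Y_Z$. The component of $e_w$ in degree zero on $Y_Z$ is the value of $h_w$ on the characteristic function of an $A$-stable compact open subgroup of $U_w$. This is a unit if $w\nmid p$. If $w\mid p$, transitivity reduces us to the case in which the subgroup is $\Lambda\otimes\Z_p$, for a $\Z[A]$-lattice $\Lambda$ with $\Lambda^A=0$. Its classifying space is then $p$-adically the torus $(\Lambda\otimes\R)/\Lambda$. The value in question is the Euler class of $\Lambda\otimes\R$, which is invertible.

At infinity, Lefschetz duality identifies $R\Gamma_c(X)$ with a shift of the chain complex of $(X,\partial X)$. The inclusion $\iota$ of the chains of the fixed submanifold becomes an isomorphism after localisation, and $\rho_\infty\iota$ is multiplication by the invertible Euler class $e_\infty$ of the normal bundle. The inclusion of Tits buildings is $A$-equivariant, so $\ev_u\circ\iota=\pm\ev_u^Z\circ\rho_u$. We may therefore take
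\[
\beta'=\pm e_\infty^{-1}\prod_we_w\cdot\Bigl(\ev^Z_u\prod_w\theta_w^Z\Bigr).
\]
By $A$-invariance the bracket is pulled back from the ordinary cohomology of $Y_Z$. It has the top degree, because each $\theta_w$ loses $\dim_pU_w$ degrees and $\sum_w\dim_pU_w=r(N^2-\dim Z)=\nu-\nu_Z$. So only the invertible degree zero components of the classes $e$ contribute to the integral.

(ii) Let $K$ be the principal congruence subgroup at $u$. Restrict $\Theta_u(\theta_S;\chi)$ to the finite Steinberg module $\St_u^K$ and to the group $A\times\pi^\Z$, and take the coefficient of the generator of $H^1(\pi^\Z)$. By base change the result is the $A$-equivariant integral of $\chi\cdot\ev_u\prod\theta_w$ over the space of level $K\pi^\Z$ at $u$. It takes values in $\Ext^*_A(\St_u^K,R)$.

We compute it as in (i). The fixed locus retracts onto $Y'_Z$. The function $\chi$ is constant there, because the determinant on $Z$ is the norm from $F'$. The group $A$ fixes no rational flag and no flag modulo $u$. So $\ev_u\circ\iota$ is the class of the finite Tits building in $\Ext_A^{m-1}(\St_u^K,R)$, and this is non-zero after localisation. The equivariant integral is this class multiplied by invertible Euler classes and by $\int_{Y'_Z}\prod\theta^Z_w$.
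\end{proof}

\section{Auxiliary places and auxiliary fields}

\subsection{}
Let $R=\Z/p^k$ and $n\le N$. If $S$ contains the $p$-adic places, the tautological bundle has an \'etale Chern class in $H^{2n}(Y_S\times\mathrm{Spec}\,\O_{E,S},R(n))$. Since $R$ is self-injective, each linear form $\phi$ on $H^1(\O_{E,S},R(n))$ defines a map $R\Gamma(\O_{E,S},R(n))\to R[-1]$, and hence a class
\[
\xi_n(\phi)\in H^{2n-1}(Y_S,R).
\]
For $n=1$ we use $\xi_1(\phi):=\phi\circ\det$, with $\phi$ a homomorphism on $\O_{E,S}^\times$.

In the same way, the map of analytic stacks $(*/G_w)\times\mathrm{Spa}\,E_w\to BG^{\rm an}$ gives continuous classes $\xi_n(\phi)\in H^{2n-1}(G_w,R)$ for linear forms $\phi$ on $H^1(E_w,R(n))$. They pull back to the corresponding global classes.

Suppose that $q_w\equiv1\pmod{p^k}$. A choice of root of unity identifies $H^1(E_w,R(n))$ with $E_w^\times\otimes R$. The dual of this module has a basis consisting of the valuation $\val$ and a discrete logarithm $\log$. Set $a=t\cdot\val+s\cdot\log$, where $s$ and $t$ are variables.

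\begin{lemma}\label{omega}
There is an operator $\Omega(a)$ at $w$, of degree $N$ and homogeneous of degree $N$ in $(s,t)$, with the following properties.
\begin{itemize}
\item[(i)] $\Omega(\val)$ is a unit multiple of $\theta_w^0$. If $N=1$ then $\Omega(a)=a$.
\item[(ii)] $N!\,\xi_n(a)\,\Omega(a)=0$ for all $n\le N$.
\item[(iii)] If $k>\ord_p(N!)$ and all blocks of $M$ have size less than $p$, then modulo $p$ the class $\CT_P(\Omega(a))$ is a non-zero multiple of the external product $\Omega^M(a)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $T$ be the diagonal torus and $\mathcal N=E_w^\times\wr S_N$ its normaliser. Restriction of compactly supported cochains to apartments gives a map $\St_w\to\text{c-}\Ind_{\mathcal N}^G\sgn$. Since $w\nmid p$, Haar measure gives
\[
\Ext^*_{G_w}(\text{c-}\Ind_{\mathcal N}^G\sgn,R)=H^*(\mathcal N,R\otimes\sgn).
\]
We define $\Omega(a)$ to be the image of the external power $a^{\otimes N}\in H^N(\mathcal N,R[s,t]\otimes\sgn)$.

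The class $\val^{\otimes N}$ is summation over the lattices in an apartment. Up to a power of $q=q_w$, the set of apartments through a given lattice has measure $|\GL_N(\F_q)|/(N!(q-1)^N)$. This is a $p$-adic unit, which proves (i).

One has $H^*(T,R)=R[y_1,\dots,y_N]\otimes\bigwedge(\val_i,\log_i)$. By the Whitney formula $\xi_n(a)|_T=\sum_ia_i\,\partial\sigma_n/\partial y_i$, where $\sigma_n$ is the elementary symmetric function of the $y_i$. This class annihilates $a_1\cdots a_N$, and (ii) follows because $[\mathcal N:T]=N!$.

By (ii), the reduction of $\CT_B(\Omega(a))$ modulo $p$ is annihilated by every $\xi_n(a)$. The matrix $(\partial\sigma_n/\partial y_i)$ has non-zero determinant, so this reduction is annihilated by every $a_i$. By its degree and homogeneity it is a constant multiple of $a_1\cdots a_N$. The Iwasawa decomposition shows that $\CT_B(\theta^0_w)$ is summation over the lattices in one apartment, that is $\pm\val_1\cdots\val_N$. So the constant is non-zero by (i). Finally, if the blocks of $M$ have size less than $p$, then the flag variety of $M$ has volume prime to $p$. The trivial representation is then a direct summand of $\Ind_{B\cap M}^M\F_p$, so the constant term map from $M$ to $T$ is injective. Transitivity now gives (iii).
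\end{proof}

\subsection{}
For each finite extension $L$ of $\Q_p(\mu_p)$ we fix, once and for all, a number field $E(L)$ that contains $\mu_{p^\infty}(L)$ and satisfies $E(L)\otimes\Q_p\cong L$. Such a field exists by Krasner's lemma, and it is admissible.

Let $F$, $u$ and $u'$ be as in \S\ref{setup}, and fix $N$. For each $v\mid p$ let $E_v$ be a copy of $E(F_v)$, whose $p$-adic place we also call $v$. Set $S_{E_v}:=\{v\}$ and $S_F:=\{v:v\mid p\}\cup\{u\}$. For each of these fields $E$ and each $n\le N$ fix a non-torsion class $x_{E,n}$ in $H^1(\O_{E,S_E},\Z_p(n))$; for $n=1$ we take the class of an $S_E$-unit.

Let $Q=\coprod_EQ_E$ be a finite set of further places of these fields with $q_w\equiv1\pmod{p^k}$. Take independent variables $s_w$, and set $a_w:=\val+s_w\log$ and $\kk:=\F_p(s_w:w\in Q)$. We form Selmer groups with coefficients in $\kk$. At $w\in Q$ we impose the line $\ker(a_w)$, which is its own orthogonal complement. At places not mentioned we impose the unramified condition.

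Let $\Sel(E_v)$ be the Selmer group of $\mu_p$ over $E_v$ with no condition at $v$. Let $\Lambda_v$ be its image in $H^1(F_v,\mu_p)\otimes\kk$. By Poitou-Tate duality $\Lambda_v$ is its own orthogonal complement, so it has dimension $[F_v:\Q_p]/2+1$.

For $j\in\Z/m$ let $\Sel_j$ be the Selmer group of $\F_p(j)$ over $F$ with the condition $\Lambda_v$ at each $v\mid p$, no condition at $u$, and the zero condition at $u'$. Let $\Sel_j^*$ be the dual Selmer group. These two groups have the same dimension by the Greenberg-Wiles formula. Indeed the $p$-adic terms cancel the archimedean terms, and the terms at $u$ and $u'$ cancel the two global terms.

\begin{lemma}\label{cheb}
There is an integer $e$ such that, for all large $k$, one can choose $Q$ of cardinality bounded independently of $k$ and with the following properties.
\begin{itemize}
\item[(i)] Each map $\Sel(E_v)\to\Lambda_v$ is injective.
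\item[(ii)] $\Sel_j=\Sel_j^*=0$ for all $j$.
\item[(iii)] For each $w\in Q_E$ and $n\le N$, the localisation of $x_{E,n}$ at $w$ is non-zero modulo $p^e$.
\end{itemize}
\end{lemma}

\begin{proof}
We add one place at a time, first for the fields $E_v$ and then for $F$. The specialisation $s_w=0$ undoes the addition of $w$. So adding a place of $E$ never enlarges any of the groups over $E$ that we wish to kill.

Let $x=x^*$ be a non-zero element of the kernel in (i), or let $x\in\Sel_j$ and $x^*\in\Sel_j^*$ be non-zero. A non-zero class inflated from $\Gal(E(\mu_{p^\infty})/E)$ is non-zero at $v$ if $E=E_v$, and at both $u$ and $u'$ if $E=F$. Hence $x$ and $x^*$ restrict to non-zero homomorphisms on the absolute Galois group of $E(\mu_{p^\infty})$. They are simultaneously non-zero on a set of measure at least $1-2/p$.

Each $x_{E,n}$ also restricts to a non-zero homomorphism on this group. For a suitable $e$, independent of $k$, the set on which one of them vanishes modulo $p^e$ has measure less than $1-2/p$. By Chebotarev's theorem there is thus a place $w$, with $q_w\equiv1\pmod{p^k}$, that satisfies (iii) and at which $x$ and $x^*$ are non-zero.

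Any class that satisfies the conditions imposed on $x$ away from $w$ is orthogonal to $x^*$ at $w$, by reciprocity, and so is unramified at $w$. After adding $w$, the new group is therefore the kernel of localisation at $w$ on the old one, and its dimension has dropped. The initial dimensions are bounded independently of $k$.
\end{proof}

\subsection{}
We fix such a set $Q$. For the group $\GL_{N'}$, with any $N'\geq1$, we define an operator at $v$ by using the field $E_v$ with maximal level:
\[
\Theta_v:=\Theta_v\bigl((\Omega(a_w))_{w\in Q_{E_v}}\bigr).
\]
It has degree $[F_v:\Q_p]N'^2/2+N'$. Let $Y$ be the space for $\GL_{N'}$ over $F$ attached to $S_F\cup Q_F$, with principal level at $u'$. We set
\[
\mathcal K_{N'}:=\int_Y\ev_u\cdot\prod_{v\mid p}\Theta_v\cdot\prod_{w\in Q_F}\Omega(a_w)
\ \in\ (\Z/p^k)[s_w:w\in Q].
\]
The integrand has degree $\nu(S_F\cup Q_F)$, as required.

\section{Non-vanishing modulo $p$}\label{nonvan}

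In this section $k$ is large and all classes are reduced modulo $p$, with coefficients extended to $\kk$. Since $\mu_p\subset E_v$, the character $\omega$ of $E_v$ is trivial. So Lemmas \ref{ct} and \ref{omega} give the following statement.
\begin{equation}\label{compat}
\parbox{.85\linewidth}{If all blocks of $M$ have size less than $p$, then the constant terms of $\Theta_v$ and $\Omega(a_w)$ along $M$ are non-zero multiples of the external products of the corresponding operators for the blocks.}
\end{equation}

\subsection{}
We first treat tori. The operators of rank one define an integrand for $\mathrm{Res}_{F'/F}\mathbb G_m$, in which we use the same operator at all places of $F'$ above a given place of $F$.

\begin{lemma}\label{torus}
In rank one, $\Theta_v$ is a non-zero multiple of the product of a basis of the linear forms on $F_v^\times\otimes\kk$ that vanish on $\Lambda_v$. The operators $\Theta_v$ and $a_w$ of rank one are $\mu_p$-invariant. For $Z=\mathrm{Res}_{F'/F}\mathbb G_m$, both of the integrals over $Y_Z$ and $Y'_Z$ in Lemma \ref{smith} are non-zero.
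\end{lemma}

\begin{proof}
Let $\Sigma=\{v\}\cup Q_{E_v}$. A character of order $p$ of the $\Sigma$-class group of $E_v$ would lie in the kernel in Lemma \ref{cheb}(i). So this class group has order prime to $p$, and $\Sel(E_v)$ is the common kernel of the $a_w$ on $\O_{E_v,\Sigma}^\times\otimes\kk$.

The group $\mu:=\mu_{p^\infty}(F_v)$ lies in $E_v$, and is killed by the $a_w$ because $k$ is large. By base change, $\Theta_v$ is the class number multiplied by the inflation of the Gysin image of $\prod a_w$ under
\[
\O_{E_v,\Sigma}^\times/\mu\to F_v^\times/\mu.
\]
Up to factors of order prime to $p$ this is a map of torsion-free abelian Poincar\'e duality groups, whose cohomology rings are exterior algebras. The first claim therefore follows from Lemma \ref{cheb}(i) by linear algebra. All the linear forms that occur kill $\mu_p$, which gives the invariance.

Let $\Sigma'$ be the set of places of $F'$ above $S_F\cup Q_F$. By the choice of $u$ and $u'$, each of the two integrals is a non-zero multiple of the $\Sigma'$-class number of $F'$ times the determinant of the above linear forms on $(\O_{F',\Sigma'}^\times/\mu(F'))\otimes\kk$. By Shapiro's lemma, $\bigoplus_j\Sel_j$ and $\bigoplus_j\Sel_j^*$ are the corresponding Selmer groups of $\mu_p$ and $\Z/p$ over $F'$, and both vanish. A character of order $p$ of the class group would lie in the second. An element in the kernel of all the linear forms would, after multiplication by a root of unity to make it trivial at $u'$, lie in the first. So both factors are non-zero.
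\end{proof}

\subsection{}
We now pass to general rank.

\begin{prop}\label{prim}
For $1\le N'\le N$ the polynomial $\mathcal K_{N'}$ is non-zero modulo $p$.
\end{prop}

\begin{proof}
Write $N'=j+lm$ with $0\le j<m$. Since $m<p$, we may apply \eqref{compat} to the centraliser $Z$ of $\mu_p^l$. Lemmas \ref{smith}(i) and \ref{torus} then show that $\mathcal K_{N'}$ is a non-zero multiple of $\mathcal K_j$, where $\mathcal K_0:=1$. It remains to treat $0<j<m$.

For any rank $i$ write $\theta$ for the family of operators $\Theta_v$ and $\Omega(a_w)$ at the $p$-adic places and at $Q_F$. Working over $F$ with maximal level, set
\[
\Psi_i:=\Theta_u(\theta)\in\Ext^i_{\GL_i(F_u)}(\St_u,\kk).
\]
The numbers $q_u$ and $q_{u'}$ have order $m$ modulo $p$. So for $i<m$ the compact subgroups of $\GL_i(F_u)$ and $\GL_i(F_{u'})$ have pro-order prime to $p$. The group containing $\Psi_i$ is then $H_0(\B_u/\GL_i(F_u),\kk)=\kk$, and by transitivity of Gysin maps $\Psi_i$ is a non-zero multiple of $\mathcal K_i$. We must therefore show that $\Psi_j\neq0$.

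Let $G=\GL_m$, and let $P$ be the standard parabolic subgroup with Levi subgroup $M=\GL_j\times\GL_{m-j}$. Since $\omega^m=1$, there is a non-trivial power $\chi$ of $\omega\circ\det$ with $\chi\varepsilon_P=1$ on $M$. Consider
\[
\Psi:=\Theta_u(\theta;\chi)\in\Ext^m_{G_u}(\St_u\otimes\chi_u,\kk).
\]
Lemmas \ref{smith}(ii) and \ref{torus} show that $\Psi\ne0$. Lemma \ref{ct} and \eqref{compat} show that $\CT_P(\Psi)$ is a multiple of $\Psi_j\otimes\Psi_{m-j}$. So it suffices to prove that $\CT_P$ is injective on this group.

By \eqref{tits}, the cone of $\Ind_{\bar P}^G\St_{M,u}\to\St_u$ is a successive extension of the complexes $(\Ind_{\bar P'}^G\kk)[m-i]$. Here $P'=M'U'$ runs over the standard parabolic subgroups not contained in $P$, and $i$ is the number of blocks of $M'$. By \eqref{adj} we need only check that
\[
H^i(M'_u,\chi_u^{-1}\delta_{P',u})=0
\]
for each of them.

If $P'=G$, then $i=1$. The group vanishes because $\chi_u$ is a non-trivial unramified character, and the subgroup on which the determinant is a unit has no quotient of order $p$.

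If $P'\ne G$, then the compact subgroups of $M'_u$ have pro-order prime to $p$. The action on the building then shows that a non-trivial unramified character of $M'_u$ has no cohomology. The exponents of $\delta_{P',u}$ on two consecutive blocks differ by the sum of the sizes of these blocks. So $\delta_{P',u}$ is the restriction of a character of $G_u$ only if there are exactly two blocks, and it equals $\chi_u$ only if $P'=P$. This completes the proof.
\end{proof}

\section{On Chern classes and the regulator}\label{zeta}

\subsection{}
We now let $k$ tend to infinity, with $Q$ chosen for each $k$ as in Lemma \ref{cheb}. The Galois cohomology complexes that occur are perfect over $\Z/p^k$ and have bounded rank. As in \cite{TW}, we pass to a subsequence along which the cardinalities $|Q_E|$ are constant and along which these complexes, the maps between them, and the operators and integrals considered below converge. We keep the same notation for the limits over $\Z_p$.

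We extend $\ord_p$ to $\Q_p(s_w:w\in Q)$ as the Gauss valuation. Proposition \ref{prim} gives
\begin{equation}\label{unit}
\ord_p(\mathcal K_N)=\ord_p(\mathcal K_1)=0.
\end{equation}

Let $E$ be $F$ or one of the $E_v$, with $r$ complex places. Let $V_{E,n}$ be the tensor product with $\Q_p$ of the limit of $H^1(\O_{E,S_E\cup Q_E},\Z/p^k(n))$, or of the $(S_E\cup Q_E)$-units if $n=1$. The valuations at the places of $Q_E$ are independent linear forms on $V_{E,n}$. Their common kernel is the corresponding space for $S_E$, and has dimension $r$ if $n\geq2$.

For $n\ge2$ let $C_{E,n}(a)$ be the limit of the Selmer complexes of $\Z/p^k(n)$ with no condition at $S_E$, with the condition $H^0\oplus\ker(a_w)[-1]$ at $w\in Q_E$, and, if $E=F$, with the zero condition at $u'$. It is the fibre of a map from a fixed complex to $\bigoplus_w(\Z_p[-1]\oplus\Z_p[-2])$, in which only the components $a_w$ vary. A fixed basis of its inverse determinant therefore defines an element
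\[
b_{E,n}(a)\in{\textstyle\bigwedge^r}V_{E,n},
\]
which is the contraction by the $a_w$ of a fixed generator of the top exterior power of $V_{E,n}$.

We write $a=\val$ for the specialisation of all $a_w$ to the valuation. This removes the places of $Q_E$. So by (A), up to a $p$-adic unit,
\begin{equation}\label{basis}
b_{F,n}(\val)=(q_u^{n-1}-1)(q_{u'}^n-1)\,
\frac{|K_{2n-2}(\O_F)|}{|K_{2n-1}(\O_F)_\tor|}\,z_n,
\end{equation}
where $z_n$ is the Chern character of a generator of $\bigwedge^r(K_{2n-1}(\O_F)/\tor)$. The same holds for $E_v$ without the first two factors.

\subsection{}
We define an element $\kappa_E(a)$ of $\bigwedge(\bigoplus_{n\le N}V_{E,n})$ by integrating products of the classes $\xi_n(\phi)$ against
\[
\ev_u\prod_{v\mid p}\tau_v\prod_{w\in Q_F}\Omega(a_w)\quad\text{if }E=F,
\qquad
\ev_v\prod_{w\in Q_{E_v}}\Omega(a_w)\quad\text{if }E=E_v.
\]
For $F$ we use principal level at $u'$. For $E_v$ we use a fixed torsion-free congruence subgroup and divide by its index. We write $b_{E,1}(a)$ for the element obtained when $N=1$. It too is the contraction by the $a_w$ of a fixed generator of a top exterior power.

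\begin{lemma}\label{volume}
One has $\kappa_E(a)=\lambda_E\,b_{E,1}(a)\wedge\cdots\wedge b_{E,N}(a)$ for a constant $\lambda_E\in\Q_p^\times$. There is a number $C_N$, depending only on $N$ and $p$, with
\[
\ord_p(\lambda_E)=rC_N+\sum_{n=2}^N\delta_n(E).
\]
\end{lemma}

\begin{proof}
We use homogeneous variables $a_w=t_w\val+s_w\log$. By Lemma \ref{omega}(ii), $\kappa_E(a)$ lies in the exterior algebra of the common kernel of the $a_w$. If $V_{E,n}$ is given degree $2n-1$, then $\kappa_E(a)$ has the top degree of that algebra. So the formula holds with $\lambda_E$ a rational function. This function has degree zero in each pair $(s_w,t_w)$, because $\kappa_E$ has degree $N$ and each $b_{E,n}$ has degree one.

The coordinates of $b_{E,n}(a)$ have no common factor. Indeed such a factor would involve some pair $(s_w,t_w)$, and the subspace defined by $b_{E,n}(a)$ would then be independent of that pair. It would thus be killed by localisation at $w$. Specialising to $a=\val$ would contradict Lemma \ref{cheb}(iii). Hence $\lambda_E$ has no poles, and so is constant.

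We evaluate it at $a=\val$, where Lemma \ref{omega}(i) allows us to omit $Q_E$ at the cost of a unit. The determinant maps our space to the corresponding space for $\GL_1$, and the classes $\xi_1$ come from the base. They account for the factor $b_{E,1}$. It remains to integrate over a fibre, which is a space for $\SL_N$.

By the Whitney formula the rational classes $\xi_n$ are restrictions of primitive stable classes, and so are determined by their values on $K_{2n-1}$. By (A) it thus suffices to compute $\int\ev\prod\tau_v\cdot\alpha$, where $\alpha$ is the product over $2\le n\le N$ of the primitive classes dual to a basis of $K_{2n-1}(\O_E)/\tor$. We may do this with real coefficients. By the definition of the regulator, $\alpha$ is represented by $C^r\prod_nR_n(E)^{-1}$ times the standard volume form of the symmetric space of $\SL_N(E\otimes\R)$. Here and below $C$ denotes a non-zero real number depending only on $N$.

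Let $d$ be the dimension of this symmetric space, and $P$ a proper parabolic subgroup with $i$ blocks. The $P(E\otimes\R)$-invariant forms compute the continuous cohomology of the Levi subgroup, which vanishes in degrees above $d-2(i-1)$. So $\alpha$ extends to a cocycle $(\alpha,(\eta_P))$ in the double complex of such forms indexed by types of parabolic subgroups. This cocycle defines an $\SL_N(E)$-equivariant lift $\tilde\alpha$ of $\alpha$ to cohomology relative to the Borel-Serre boundary. The forms $\eta_P$ are bounded, and an arithmetic quotient is exhausted by compact manifolds with corners whose faces have volume tending to zero \cite{Le}. Hence the integral of $\tilde\alpha$ over an arithmetic quotient is the integral of the form $\alpha$.

The pairing $\ev_w$ is also a relative class, and its image in absolute cohomology is $\pm\tau_w$. In a product of two relative classes one may forget the supports of either factor, so $\ev_w\cdot\alpha=\pm\tau_w\cdot\tilde\alpha$.

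For $\SL_N(E_w)$ and real coefficients, $\tau_w$ is $\pm\prod_{n=2}^N(q_w^{n-1}-1)$ times summation over the vertices of one type. Indeed the two operators lie in a space of dimension one, and $\tau_w$ is the map $R\Gamma_c\to R\Gamma$ for the building. Its integral over the quotient by a torsion-free cocompact lattice is therefore the Euler characteristic, and the ratio is given by Serre's formula \cite{Se}. This factor is a $p$-adic unit if $w\mid p$.

Finally, $\SL_N$ has Tamagawa number one. So at maximal level the volume is $C^r|d_E|^{(N^2-1)/2}\prod_{n=2}^N\zeta_E(n)$, where $d_E$ is the discriminant. By the functional equation this has the form $C^r\prod_n|\zeta_E^*(1-n)|$. For $E=F$ the level at $u'$ multiplies it by $\prod_n(q_{u'}^n-1)$ and a power of $q_{u'}$. Up to a $p$-adic unit, the integral for $F$ is thus
\[
C^r\prod_{n=2}^N(q_u^{n-1}-1)(q_{u'}^n-1)\frac{\zeta_F^*(1-n)}{R_n(F)},
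\]
and similarly for $E_v$ without the factors at $u$ and $u'$. The integral is rational, so $C^r$ is rational. Comparison with \eqref{basis} gives the claim; the factors $(n-1)!$ from (A) are absorbed in $C_N$.
\end{proof}

\subsection{}
For $v\mid p$ set $W_{v,n}:=H^1(F_v,\Q_p(n))$ and $W_v:=\bigoplus_{n=1}^NW_{v,n}$. We write $\Ext^*_{G_v}(\St_v,\Z_p)$ for the inverse limit of the groups with coefficients $\Z/p^k$.

\begin{lemma}\label{local}
The module $\Ext^*_{G_v}(\St_v,\Z_p)$ is finitely generated. Its tensor product with $\Q_p$ is free on $\tau_v$ over the exterior algebra $\bigwedge W_v^*$, acting through the classes $\xi_n$. There is a non-zero linear form $\mathrm{tr}_v$ on its top degree, depending only on $F_v$ and $N$, such that
\[
\mathrm{tr}_v(\Theta_v\cdot\gamma)=\langle\kappa_{E_v}(a),\gamma\rangle
\qquad\text{for all }\gamma\in{\textstyle\bigwedge}W_v^*.
\]
\end{lemma}

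\begin{proof}
The compactly supported cochains of $\B_v$ form a finite complex of representations induced from compact open subgroups. Their cohomology is finitely generated and is rationally the cohomology of the Lie algebra, by Lazard's theorem. By Huber and Kings \cite[\S1.3]{HK2} the latter is the exterior algebra on the classes $\xi_n(\phi)$, where for $n=1$ one restricts $\phi$ to the units. The rational $\Ext$ groups are therefore the tensor product of this algebra with the homology of $\B_v/G_v$, which is that of a circle. By the formula for $\tau_v$ in the preceding proof, this homology is spanned by $\tau_v$ and $\tau_v\cdot(\val\circ\det)$. This proves the first two claims.

Let $\mathrm{tr}_v$ be the trace map of the stack $\B_v/G_v$, which is non-zero by Poincar\'e duality for compact $p$-adic Lie groups. With coefficients $\Z/p^k$ it is defined after multiplication by a power of $p$ independent of $k$, since the finitely many isotropy groups have torsion-free open subgroups. The last formula is then the projection formula together with the transitivity of Gysin maps. It holds up to torsion of bounded exponent for each $k$, and hence exactly in the limit.
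\end{proof}

\subsection{}
We now prove Proposition \ref{key}. For each $v$ and $n$ choose a generator $\Delta_{v,n}$ of the top exterior power of $W_{v,n}$, depending only on $F_v$. For $n\ge2$ we take the one given by a basis of the inverse determinant of $R\Gamma(F_v,\Z_p(n))$.

By Lemma \ref{local}, $\Theta_v=\tau_v\gamma_v$ in rational cohomology, where $\gamma_v$ is the Hodge dual of the localisation of $\kappa_{E_v}(a)$, multiplied by a non-zero constant depending only on $F_v$ and $N$. By definition $\mathcal K_N=\pm\langle\kappa_F(a),\prod_v\gamma_v\rangle$. Lemma \ref{volume} therefore gives
\begin{equation}\label{product}
\mathcal K_N=\pm\lambda_F\prod_{v\mid p}\bigl(\lambda_{E_v}\,c_{v,N}\bigr)\prod_{n=1}^ND_n,
\qquad
D_n:=\frac{b_{F,n}(a)\wedge\bigwedge_vb_{E_v,n}(a)}{\bigwedge_v\Delta_{v,n}}.
\end{equation}
Here the numerator of $D_n$ is localised to $\bigoplus_vW_{v,n}$, and $c_{v,N}\in\Q_p^\times$ depends only on $F_v$ and $N$. The same formula in rank one, together with \eqref{unit}, shows that $\ord_p(D_1)=-\sum_v\ord_p(c_{v,1})$.

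For $n\ge2$, the element $D_n$ is the determinant of the complex
\[
\mathrm{Cone}\Bigl(C_{F,n}(a)\oplus\bigoplus_vC_{E_v,n}(a)\to\bigoplus_vR\Gamma(F_v,\Z_p(n))\Bigr)[-1],
\]
taken over the valuation ring of the Gauss valuation. We claim that its reduction to the residue field $\kk$ is acyclic.

By Lemma \ref{cheb}(i) and Poitou-Tate duality, the reduction of $C_{E_v,n}(a)$ has cohomology $H^0(F_v,\kk(n))$ in degree zero, $\Lambda_v$ in degree one, and no other cohomology. The reduction of the cone is therefore the Selmer complex over $F$ for the conditions that define $\Sel_n$. Because of the zero conditions at $u'$ and, on the dual side, at $u$, its only cohomology groups are $\Sel_n$ and the dual of $\Sel_n^*$. These vanish by Lemma \ref{cheb}(ii). Hence $\ord_p(D_n)=0$.

Taking valuations in \eqref{product}, and using \eqref{unit} and Lemma \ref{volume}, we obtain
\[
\sum_{n=2}^N\delta_n(F)=-\sum_{v\mid p}\Bigl([F_v:\Q_p]\,C_N+\sum_{n=2}^N\delta_n(E(F_v))+\ord_p(c_{v,N}/c_{v,1})\Bigr).
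\]
Each summand on the right depends only on $F_v$ and $N$. This proves Proposition \ref{key}, and so completes the proof of Theorem \ref{main}. \qed

\end{document}
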